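\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{pr}{Proposition}
\begin{document}

\begin{center}
\begin{Large}\begin{bf}Uniform equivalence of the Hilbert ball with its sphere, and coarse inequivalence of the spaces $\ell_p$ for $p\leq 1$\end{bf}\end{Large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

Two metric spaces $M$ and $N$ are {\sl uniformly homeomorphic\/}, written $M\approx N$, if some bijection between them is uniformly continuous in both directions. They are {\sl coarsely equivalent\/} if there are maps $f:M\to N$, $g:N\to M$ and a non-decreasing $\varphi:[0,\infty)\to[0,\infty)$ such that
\begin{enumerate}
\item $d(fx,fx')\leq\varphi(d(x,x'))$ and $d(gy,gy')\leq\varphi(d(y,y'))$,
\item $gf$ and $fg$ are at bounded distance from the identity maps.
\end{enumerate}
A uniform homeomorphism between quasi-Banach spaces is a coarse equivalence, as one sees by subdividing segments. Scalars are real. We write $B_X$ and $S_X$ for the closed unit ball and the unit sphere of $X$, and $B$ and $S$ for those of $H=\ell_2$. For a bounded metric space $M$, the power $M^{\mathbb N}$ has the metric $\sum_n2^{-n}d(x_n,y_n)$.

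Randrianarivony \cite{R} identified the quasi-Banach spaces with a coarse embedding into a Hilbert space as the subspaces of $L_0$. By \cite{AMM} these are also the ones with a uniform embedding. Here we pass from embeddings to homeomorphisms, first for unit balls and then for whole spaces. To the best of my knowledge, the three questions answered below were open.

The first concerns the Hilbert ball itself. Klee \cite{Kl} proved that $B$ is homeomorphic to $S$. Benyamini and Sternfeld \cite{BS} proved that $S_X$ is a Lipschitz retract of $B_X$ for every infinite-dimensional normed space $X$. It is an old problem whether $B_X$ can be uniformly or Lipschitz homeomorphic to $S_X$ (see \cite[Chapter 9]{BL}, \cite{N}, \cite{GK}).

\begin{thm}
$B\approx S\approx B^{\mathbb N}$. The unit ball and the unit sphere of $\ell_1$ are bi-Lipschitz equivalent.
\end{thm}

Transporting the rotations of $S$ shows that any point of $B$ can be moved to any other by a uniform homeomorphism of $B$. Transporting $x\mapsto-x$ gives a uniformly continuous involution of $B$, and a Lipschitz involution of $B_{\ell_1}$, without approximate fixed points.

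The second question is which other balls are uniformly homeomorphic to $B$. Odell and Schlumprecht \cite{OS} and Chaatit \cite{C} proved that $S_X\approx S$, and so $B_X\approx B$, for separable infinite-dimensional Banach lattices of finite cotype. For a subspace $X$ of a superreflexive lattice, Kalton \cite{K} obtained the conclusion for $\ell_2(X)$. The equivalence $B\approx B^{\mathbb N}$ lets us reach $X$ itself.

\begin{thm}
Let $X$ be a separable infinite-dimensional Banach space. Then $B_X\approx S_X\approx B$ in each of the following cases.
\begin{enumerate}
\item[(a)] $X$ contains an infinite unconditional basic sequence and is a subspace of a quotient of a superreflexive space $Z$ with $B_Z\approx B$.
\item[(b)] $X$ is a subspace or a quotient of a superreflexive Banach lattice, for instance of $L_p$ with $1<p<\infty$.
\item[(c)] $X$ has type greater than $1$ and coarsely embeds into a Hilbert space.
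\end{enumerate}
\end{thm}

The third question concerns the basic non-locally convex spaces in the class of \cite{R}. For $p\geq1$ the spaces $\ell_p$ are known to be uniformly distinct \cite[Chapter 10]{BL}. For $p,q\leq1$, Weston \cite{W} separated $\ell_p$ from $L_q[0,1]$, which leaves the comparison of $\ell_p$ with $\ell_q$. The Mazur map shows that their balls cannot tell them apart. Recall that a space is {\sl $q$-normed\/} if $\|x+y\|^q\leq\|x\|^q+\|y\|^q$.

\begin{thm}
Let $0<p<q\leq1$. A quasi-Banach space containing uniformly complemented copies of the spaces $\ell_p^n$ is not coarsely equivalent to any $q$-normed space. In particular, for $0<p<1$ the space $\ell_p$ is neither coarsely equivalent nor uniformly homeomorphic to any Banach space, or to $\ell_r$ for any $r\neq p$.
\end{thm}

\bigskip

Call a bijection between metric spaces a {\sl bounded equivalence\/} if it and its inverse take bounded sets to bounded sets and are uniformly continuous on them. We use two standard facts (compare \cite[Chapter 9]{BL}).
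\begin{enumerate}
\item[(A)] Let $\Phi$ be a positively homogeneous bounded equivalence between cones in normed spaces. Then $\|\Phi x\|$ is comparable to $\|x\|$, and $x\mapsto(\|x\|/\|\Phi x\|)\Phi x$ is a norm-preserving bounded equivalence. It is bi-Lipschitz if $\Phi$ is.
\item[(B)] The Mazur map $(t_n)\mapsto(|t_n|^{-1/2}t_n)$ is a bounded equivalence from $\ell_1$ to $\ell_2$ and from $\ell_1(H)$ to $\ell_2(H)$. It preserves unit balls and unit spheres.
\end{enumerate}

Theorem 1 rests on two propositions. In both, a single sequence is read forwards and backwards through a retraction. This device goes back to Toru\'nczyk's work on absolute retracts as topological factors of normed spaces \cite{T}; the point here is that it can be made bi-Lipschitz. The recursion in Proposition 1 is Lindley's recursion from queueing theory. When two sequences are compared, the second is marked by primes, and $\Delta u$ means $u-u'$.

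\begin{pr}
There is a positively homogeneous bi-Lipschitz map of $\ell_1$ onto $\ell_1\times[0,\infty)$.
\end{pr}

\noindent{\it Proof:} Consider the real sequences $y=(y_n)_{n\geq1}$ which are eventually equal to a constant $m\geq0$. Put $y_0=0$ and
$$t_n=y_n-y_{n-1}^+,\qquad s_n=y_n-y_{n+1}^+\qquad(n\geq1).$$
Solving the first equation forwards shows that $y\mapsto t$ is a bijection onto the space $c_{00}$ of finitely supported sequences. Solving the second backwards shows that $y\mapsto(s,m)$ is a bijection onto $c_{00}\times[0,\infty)$. Both are positively homogeneous, and
\begin{equation}\label{st}
t_1=y_1,\qquad s_n+t_{n+1}=-y_n^--y_{n+1}^-.
\end{equation}

For two such sequences we have $|\Delta y_n^+|+|\Delta y_n^-|=|\Delta y_n|$. This is at most $|\Delta t_n|+|\Delta y_{n-1}^+|$, and also at most $|\Delta s_n|+|\Delta y_{n+1}^+|$. Summing over $n$ gives
$$|\Delta m|+\sum_n|\Delta y_n^-|\leq\|\Delta t\|_1,\qquad
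|\Delta y_1^+|+\sum_n|\Delta y_n^-|\leq\|\Delta s\|_1+|\Delta m|.$$
By (\ref{st}), the bijection $t\mapsto(s,m)$ and its inverse are $4$-Lipschitz. It therefore extends to a bi-Lipschitz bijection between the completions. \hfill$\Box$

\bigskip

Next we replace the half-line by the Hilbert ball. Comparing squared norms, as we do below, is familiar from the theory of the stop operator \cite{BK}. There it gives Lipschitz bounds on bounded sets. We need a global bound, so we add a damping term.

\begin{pr}
There is a bi-Lipschitz map of $\ell_1(H)$ onto $\ell_1(H)\times B$ which takes $0$ to $(0,0)$.
\end{pr}

\noindent{\it Proof:} Let $r(y)=y/\max(1,|y|)$ be the nearest point map onto $B$; it is $1$-Lipschitz. Put $\alpha(t)=\frac12\min(|t|,1)$. Since $\alpha$ is $\frac12$-Lipschitz, $t\mapsto t+(1-\alpha(t))m$ is a bijection of $H$ for each $m\in B$.

Given $m_0\in B$ and $y_1,\dots,y_N\in H$, put $m_n=r(y_n)$ and $q_n=y_n-m_n$. Define $t_1,\dots,t_N$ and $s_1,\dots,s_{N-1}$ by
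\begin{equation}\label{rec}
y_n=t_n+(1-\alpha(t_n))m_{n-1},\qquad y_n=s_n+(1-\alpha(s_n))m_{n+1}.
\end{equation}
Note that $|q_n|=\operatorname{dist}(y_n,B)\leq|t_n|$. We claim that for any two sets of data
\begin{equation}\label{main}
|\Delta y_N|+\sum_{n<N}|\Delta s_n|\leq CT,\qquad\mbox{where }\ T=|\Delta m_0|+\sum_{n\leq N}|\Delta t_n|
\end{equation}
and $C$ is an absolute constant.

We first estimate the $m_n$. Put
$$d_n=|\Delta m_n|,\qquad a_n=\alpha(t_n),\qquad e_n=a_nd_{n-1}+|\Delta t_n|.$$
From $\Delta y_n=\Delta t_n+(1-a_n)\Delta m_{n-1}-(\Delta a_n)m'_{n-1}$ we get
\begin{equation}\label{step}
|\Delta(y_n-m_{n-1})|\leq2e_n,\qquad d_n\leq|\Delta y_n|\leq(1-a_n)d_{n-1}+2|\Delta t_n|.
\end{equation}
Summing the second inequality gives $d_N+\sum a_nd_{n-1}\leq2T$. Using also $a_n\leq\frac12$, we obtain
\begin{equation}\label{sum}
d_N\leq2T,\qquad\sum_{n\leq N}e_n\leq3T,\qquad a_nd_n\leq e_n,\qquad a_nd_{n+1}\leq e_n+e_{n+1}.
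\end{equation}

To estimate the $q_n$, put $w_n=\big|\Delta(|m_n|^2)\big|\leq2d_n$. We show that
\begin{equation}\label{pot}
w_n+|\Delta q_n|\leq w_{n-1}+19e_n.
\end{equation}
If $|t_n|\geq1$ or $|\Delta t_n|\geq1$, then $d_{n-1}\leq2e_n$. Hence $|\Delta y_n|\leq4e_n$, and the left side of (\ref{pot}) is at most $4|\Delta y_n|\leq16e_n$.

Otherwise $|t_n|=2a_n$ and $|t_n'|\leq2$. Write $|y_n|^2-|m_{n-1}|^2=\langle u,v\rangle$, where $u=y_n-m_{n-1}$ and $v=y_n+m_{n-1}$. Then
$$|u|\leq3a_n,\qquad|v'|\leq4,\qquad|\Delta u|\leq2e_n,\qquad|\Delta v|\leq2e_n+2d_{n-1}.$$
Therefore $|\Delta\langle u,v\rangle|\leq|\Delta u||v'|+|u||\Delta v|\leq17e_n$. Now $|y_n|^2$ is the sum of $|m_n|^2=\min(|y_n|^2,1)$ and $(|y_n|^2-1)^+$. Both terms are non-decreasing functions of $|y_n|$, and the second grows at least as fast as $|q_n|=(|y_n|-1)^+$. Thus
$$w_n+\big|\Delta(|q_n|)\big|\leq\big|\Delta(|y_n|^2)\big|\leq w_{n-1}+17e_n.$$
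Since $q_n=|q_n|m_n$, we also have $|\Delta q_n|\leq\big|\Delta(|q_n|)\big|+|q_n|d_n$, and $|q_n|d_n\leq2a_nd_n\leq2e_n$. This proves (\ref{pot}). Summing it gives
\begin{equation}\label{q}
\sum_{n\leq N}|\Delta q_n|\leq59T.
\end{equation}

Finally we estimate the $s_n$. By (\ref{rec}),
$$s_n-\alpha(s_n)m_{n+1}=q_n+q_{n+1}-(y_{n+1}-m_n).$$
The left side has norm at least $\frac12|s_n|$, and the right side has norm at most $|t_n|+\frac52|t_{n+1}|$. So $\alpha(s_n)\leq5(a_n+a_{n+1})$. Taking differences in the same identity and using (\ref{step}), we get
$$\tfrac12|\Delta s_n|\leq|\Delta q_n|+|\Delta q_{n+1}|+2e_{n+1}+5(a_n+a_{n+1})d_{n+1}.$$
Since $|\Delta y_N|\leq d_N+|\Delta q_N|$, the claim (\ref{main}) follows from (\ref{sum}) and (\ref{q}).

Now take $m_0=0$, and let $y$ range over the sequences in $H$ which are eventually equal to some $m\in B$. As in Proposition 1, the equations (\ref{rec}) give a bijection $t\mapsto(s,m)$ from the finitely supported sequences onto the pairs with $s$ finitely supported and $m\in B$. It is Lipschitz by (\ref{main}) with $N$ large.

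For the inverse, apply (\ref{main}) to the reversed list $y_N,\dots,y_1$, with $N$ large and $m$ in place of $m_0$. Reversal exchanges the two equations in (\ref{rec}), so
$$|\Delta y_1|+\sum_{n\geq2}|\Delta t_n|\leq C\Big(|\Delta m|+\sum_n|\Delta s_n|\Big).$$
As $t_1=y_1$, the inverse is Lipschitz too. It remains to pass to the completions. \hfill$\Box$

\bigskip

\noindent{\it Proof of Theorem 1:}

By Proposition 1 and (A), $S_{\ell_1}$ is bi-Lipschitz equivalent to
$$\{(s,m):\ m\geq0,\ \|s\|_1+m=1\},$$
and $(s,m)\mapsto s$ is a bi-Lipschitz map of this set onto $B_{\ell_1}$. By (B) it follows that $S\approx B$.

Let $E=\ell_1(H)$, and let $\Phi$ be the map of Proposition 2. The maps $x\mapsto2^{-n}\Phi(2^nx)$ take $E$ onto $E\times2^{-n}B$, fix the origin, and have the same bi-Lipschitz constants. Their $\ell_1$-sum is a bi-Lipschitz map of $\ell_1(E)$ onto $\ell_1(E)\times M$, where $M=B^{\mathbb N}$. Since $\ell_1(E)$ is isometric to $E$, (B) shows that
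\begin{equation}\label{abs}
H\ \mbox{ is boundedly equivalent to }\ H\times M.
\end{equation}
We deduce that $S\approx S\times M$ by a uniform version of Brown's shrinking argument \cite{Br}.

For a non-empty closed subset $A$ of a metric space $Z$, let $Z/A$ be the space obtained by collapsing $A$ to a point, with distance $\min\{d(x,y),\,d(x,A)+d(y,A)\}$. Call a set {\sl remote\/} if it has positive distance from $A$. Suppose that a bijection $Z\setminus A\to Z'\setminus A'$ and its inverse take remote sets to remote sets and are uniformly continuous on them. Then $Z/A\approx Z'/A'$. Indeed, given $\epsilon>0$, there is $\delta>0$ such that points within $\delta$ of $A$ go to points within $\epsilon$ of $A'$, and the map is uniformly continuous on $\{x:d(x,A)\geq\delta/2\}$. The same holds for the inverse.

Fix $x_0\in S$, and put $Z=S\times M$ and $A=\{x_0\}\times M$. Stereographic projection identifies $S\setminus\{x_0\}$ with $H$. It matches remote sets with bounded sets and is bi-Lipschitz on each of them. So (\ref{abs}) gives $S\approx Z/A$. It remains to show that $Z/A\approx Z$.

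Fix $z\in A$. For $0<\rho<1$ let $U(\rho)=\{x\in S:|x-x_0|<\rho\}\times M$, and put $U_n=U(2^{-n})$. Project the cap stereographically from $-x_0$, stretch the resulting open ball radially onto $H$, and apply (\ref{abs}) and a translation. This gives a bijection $h_n:U_n\to H$ with $h_n(z)=0$. Under $h_n$, the bounded sets correspond to the subsets of the sets $U(\rho)$ with $\rho<2^{-n}$, and on each of these $h_n$ is a uniform homeomorphism onto its image.

Choose $R$ with $h_n(U_{n+1})\subset RB$. For small $\delta>0$, let $\theta$ be a radial bi-Lipschitz homeomorphism of $H$ which takes $RB$ onto $\delta B$ and is the identity outside $2RB$. The map $h_n^{-1}\theta h_n$ is the identity outside some $U(\rho)$ with $\rho<2^{-n}$. It therefore extends by the identity to a uniform homeomorphism $g_n$ of $Z$, and $g_n(z)=z$.

Put $G_n=g_1\circ\cdots\circ g_n$. Choosing $\delta$ small enough at stage $n$, we arrange that the open neighbourhood $V_n=G_n(U_{n+1})$ of $z$ has diameter at most $2^{-n}$. For $k\geq n$ we have $G_k=G_n$ outside $U_{n+1}$. Hence the $G_n$ fit together to form a bijection $Z\setminus A\to Z\setminus\{z\}$, which restricts to a uniform homeomorphism of $Z\setminus U_{n+1}$ onto $Z\setminus V_n$ for every $n$. The remote sets on the two sides are exactly the subsets of these sets. So $Z/A\approx Z/\{z\}=Z$.

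We conclude that $B\approx S\approx S\times B^{\mathbb N}\approx B\times B^{\mathbb N}\approx B^{\mathbb N}$. \hfill$\Box$

\bigskip

\noindent{\it Proof of Theorem 2:}

Write $V\sim V'$ if there is a positively homogeneous bounded equivalence from $V$ to $V'$. We recall a standard splitting. Let $Y$ be a closed subspace of a superreflexive space $V$. Renorm $V$ to be uniformly convex, let $Q:V\to V/Y$ be the quotient map, and let $\sigma(u)$ be the element of least norm in $Q^{-1}(u)$. The map $\sigma$ is homogeneous and norm-preserving. Since $\|\sigma u+\sigma v\|\geq\|u+v\|$, uniform convexity makes it uniformly continuous on the unit sphere, and hence on bounded sets. The map $x\mapsto(x-\sigma Qx,Qx)$ and (A) then give
\begin{equation}\label{split}
V\sim Y\times V/Y,\qquad B_V\approx B_Y\times B_{V/Y}.
\end{equation}

(a) Let $Y\subset X$ be spanned by an infinite unconditional basic sequence. By \cite{OS}, $S_Y\approx S_{\ell_1}$, and homogeneous extension gives $Y\sim\ell_1$. Thus $X\sim\ell_1\times X/Y$. Proposition 1 yields $X\sim X\times[0,\infty)$, so $S_X\approx B_X$ as in the proof of Theorem 1. We also have $X\sim X\times\ell_1$, so $B_X\approx B_X\times B$.

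Two applications of (\ref{split}) give a bounded metric space $N$ with $B\approx B_Z\approx B_X\times N$. A uniform homeomorphism of bounded metric spaces induces one of their countable powers. Theorem 1 therefore allows us to use Pe\l czy\'nski's decomposition method:
$$B\approx B^{\mathbb N}\approx B_X^{\mathbb N}\times N^{\mathbb N}\approx B_X\times B_X^{\mathbb N}\times N^{\mathbb N}\approx B_X\times B\approx B_X.$$

(b) A separable subspace $X$ of a superreflexive lattice lies in a separable closed sublattice $Z$, and $B_Z\approx B$ by \cite{C}. Every infinite-dimensional subspace of an order continuous Banach lattice contains an unconditional basic sequence \cite[Theorem 1.c.9]{LT}, so (a) applies.

If $X$ is a quotient of a superreflexive lattice, the case just proved applies to $X^*$. Renorm $X$ to be uniformly convex and uniformly smooth. The duality map then gives $X\sim X^*$, and (A) finishes this case.

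(c) By \cite{R}, $X$ is isomorphic to a subspace of some $L_0(\mu)$. A subspace of $L_0$ of type $p$ embeds into $L_r$ for every $r<p$ \cite[Theorem 8.15]{BL}. We may take $r>1$ and apply (b). \hfill$\Box$

\bigskip

The last proof combines a volume count with Brouwer's theorem, which Gorelik \cite{Go} brought into the uniform classification of Banach spaces.

\bigskip

\noindent{\it Proof of Theorem 3:}

Suppose that $f:X\to Y$ and $g:Y\to X$ form a coarse equivalence, where $Y$ is $q$-normed. Let $J_n:\ell_p^n\to X$ and $P_n:X\to\ell_p^n$ be uniformly bounded operators with $P_nJ_n=\mathrm{id}$. Put $f_n=fJ_n$ and $g_n=P_ng$. After rescaling the quasi-norm of $Y$, there is a constant $C$, independent of $n$, such that
$$\|x-x'\|_p\leq1\ \Longrightarrow\ \|f_nx-f_nx'\|\leq1,$$
$$\|y-y'\|\leq1\ \Longrightarrow\ \|g_ny-g_ny'\|_p\leq C.$$

Triangulate $\mathbb R^n$ by the simplices
$$v+\{1\geq x_{\pi(1)}\geq\dots\geq x_{\pi(n)}\geq0\},$$
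where $v\in\mathbb Z^n$ and $\pi$ is a permutation. Let $F:\mathbb R^n\to Y$ be the continuous map which agrees with $f_n$ on $\mathbb Z^n$ and is affine on each simplex. Consecutive vertices of a simplex differ by a coordinate vector. So on each simplex $F(x)-F(x')=\sum_i(x_i-x_i')u_i$ with $\|u_i\|\leq1$, and hence $\|F(x)-F(x')\|\leq\|x-x'\|_q$ there.

Let $k=\lceil n^{1/q}\rceil\geq n$. Each simplex is covered by $\binom{k+n-1}{n}$ cubes of side $1/k$, one for each monotone $n$-tuple in $\{0,\dots,k-1\}$. Call the intersections of the simplex with these cubes {\sl pieces\/}. Each unit cube of the lattice is the union of
$$n!\binom{k+n-1}{n}\leq(2k)^n$$
pieces. The image of a piece under $F$ has diameter at most $1$. So its image under $\phi=g_nF$ has $\ell_p$-diameter at most $C$. Moreover $F$ is at bounded distance from $f_n$, so $\phi$ is at bounded distance from the identity of $\mathbb R^n$. This last bound may depend on $n$.

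We now replace $\phi$ by a continuous map. Ordinary averages are not controlled in $\ell_p^n$, so we use trimmed means. For a finitely supported probability measure $\nu$ on $\mathbb R$ with quantile function $Q_\nu$, put $b(\nu)=3\int_{1/3}^{2/3}Q_\nu(u)\,du$. For fixed atoms, $b(\nu)$ depends continuously on the weights. For $\frac13\leq u\leq\frac23$, both closed half-lines with endpoint $Q_\nu(u)$ have mass at least $\frac13$. Therefore
$$|b(\nu)-c|^p\leq3\int|t-c|^p\,d\nu(t)\qquad(c\in\mathbb R).$$
Choose a locally finite partition of unity $(\lambda_j)$ on $\mathbb R^n$, and points $z_j$, such that $\|F(x)-F(z_j)\|\leq1$ whenever $\lambda_j(x)>0$. Define $\psi:\mathbb R^n\to\mathbb R^n$ coordinatewise by
$$\psi(x)_i=b\Big(\sum_j\lambda_j(x)\,\delta_{\phi(z_j)_i}\Big).$$
Then $\psi$ is continuous and $\|\psi(x)-\phi(x)\|_p^p\leq3C^p$. Hence $\psi$ takes each piece into a translate of $C'B_{\ell_p^n}$, where $C'=4^{1/p}C$.

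Choose an integer $D$ with $\|\psi(x)-x\|_\infty\leq D$ for all $x$. For $y\in\mathbb R^n$, the map $x\mapsto y+x-\psi(x)$ sends $y+[-D,D]^n$ into itself. It has a fixed point $x$ there, and then $\psi(x)=y$. So for every integer $R\geq1$, the cube $[-R,R]^n$ is covered by the images of the pieces of $[-R-D,R+D]^n$. Comparing volumes and letting $R\to\infty$ gives
$$1\leq2kC'\operatorname{vol}(B_{\ell_p^n})^{1/n}.$$
But $\operatorname{vol}(B_{\ell_p^n})=(2\Gamma(1+1/p))^n/\Gamma(1+n/p)$, so the right side is $O(n^{1/q-1/p})$. This tends to $0$ because $p<q$, a contradiction.

For the last assertion, note that Banach spaces are $1$-normed and that $\ell_r$ is $\min(r,1)$-normed. When $r<p$, exchange the roles of $p$ and $r$. \hfill$\Box$

\bigskip

These arguments do not decide whether $B$ and $S$ are bi-Lipschitz equivalent, since the Mazur map is not Lipschitz. Nor do they classify the spaces $L_p[0,1]$ for $p<1$, which have no non-zero finite-dimensional complemented subspaces.

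\end{document}
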